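\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\tK}{\widetilde K}
\newcommand{\txi}{\tilde\xi}
\newcommand{\uk}{\underline k}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\sa}{\mathsf a}
\newcommand{\Rea}{\operatorname{Re}}
\allowdisplaybreaks

\begin{document}
\title{The sharp Sobolev transition threshold for Couette flow\\ in the Navier--Stokes--Coriolis system}
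\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the Sobolev transition threshold of three-dimensional rotating Couette flow with positive Bradshaw--Richardson number. It equals $2/3$, both on $\T\times\R^2$ and on $\T\times\R\times\T$. If the perturbation is smaller than $\epsilon_0\nu^{2/3}$ in $H^4$, the solution is global, stays of its initial size, and exhibits inviscid damping and enhanced dissipation. Previously, stability was known for exponents $\alpha>2/3$ and localized data on the first domain, and for $\alpha\ge5/6$ on the second. Conversely, for every $\alpha\in(0,2/3)$ and every $s$, there are perturbations of size $\nu^\alpha$ in $H^s$ whose $L^2$ norm later exceeds $\nu^\alpha$ by a positive power of the Reynolds number. The stability proof combines a frequency-wise $L^1_t$ damping estimate with a modified energy for the zero modes. The instability comes from a chain of echoes driven by a sheared spanwise velocity.
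\end{abstract}

\section{Introduction}

We study the rotating incompressible Navier--Stokes equations
\[
\partial_tv+v\cdot\nabla v+\beta e_3\times v-\nu\Delta v+\nabla P=0,\qquad \operatorname{div}v=0,
\]
for $(x,y,z)\in\T\times\DD$, where $\T=\R/2\pi\Z$ and $\DD=\R^2$ or $\R\times\T$. Here $\nu$ is the inverse Reynolds number and $\beta$ measures the rotation. The Couette flow $(y,0,0)$ is a steady state, and the perturbation $u=v-(y,0,0)$ solves
\begin{equation}\label{NSC}
\begin{cases}
\partial_tu+y\partial_xu+\mathsf Mu-\nu\Delta u+\nabla P=-u\cdot\nabla u,\qquad \mathsf Mu=\big((1-\beta)u^2,\beta u^1,0\big),\\
\operatorname{div}u=0,\qquad u|_{t=0}=u_{in}.
\end{cases}
\end{equation}
Throughout, the Bradshaw--Richardson number is assumed positive:
\[
B_\beta=\beta(\beta-1)>0.
\]
We write $u_0$ for the $x$-average of $u$ (the zero modes) and $u_{\ne}=u-u_0$ (the non-zero modes).

\subsection{Background and known results}

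The transition threshold problem goes back to Trefethen et al.\ \cite{TTRD}. In the formulation of Bedrossian, Germain and Masmoudi \cite{BGM}, one fixes a norm and asks for the least $\alpha$ such that perturbations of size $\ll\nu^\alpha$ are stable. Without rotation, the lift-up effect amplifies the zero modes by a factor $\nu^{-1}$. Sobolev stability was then proved for $\alpha=3/2$ in \cite{BGM}, and for $\alpha=1$ by Wei and Zhang \cite{WZ}.

When $B_\beta>0$, lift-up is replaced by inertial waves. On $\T\times\R\times\T$, Huang, Sun and Xu \cite{HSX} obtained $\alpha=1$. Coti Zelati, Del Zotto and Widmayer \cite{CDW} obtained $\alpha=8/9$ for data with zero $(x,z)$-average. The best results we know for \eqref{NSC} are those of Li, Sun, Wang, Wei and Zhang \cite{LSWWZ}. Using Strichartz estimates, they proved stability if
\begin{align*}
\|(1+\partial_z)u_{in}\|_{H^5\cap W^{2,1}}&\le\epsilon_0\nu^\alpha,\quad \alpha>\tfrac23, &&\text{on }\T\times\R^2,\\
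\|(1+\partial_z)u_{in}\|_{H^5}&\le\epsilon_0\nu^{5/6} &&\text{on }\T\times\R\times\T,
\end{align*}
and they proposed $2/3$ as the natural exponent. Sizes $\nu^{2/3}|\log\nu|^{-C}$ have since been reached for two Boussinesq systems. Chen and Zhang \cite{CZ} treat stratified flow on $\T\times\R^2$. Huang, Luo, Sun, Wu and Xu \cite{HLSWX} treat rotating, vertically stratified flow on $\T\times\R\times\T$ with $B_\beta>1/4$.

All these results bound the threshold from above. In two dimensions, Li, Masmoudi and Zhao \cite{LMZ} proved a sharp lower bound at low regularity. At high regularity the expected obstruction is a chain of echoes. Such chains were constructed by Bedrossian \cite{B} for the Vlasov--Poisson equation, and by Deng--Masmoudi \cite{DM} and Deng--Zillinger \cite{DZ} for two-dimensional inviscid Couette flow. Zhao and Zi \cite{ZZ} recently used echo growth to show sharpness of a Sobolev threshold for the Vlasov--Poisson--Landau equation. We know of no earlier lower bound for \eqref{NSC} with $B_\beta>0$.

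\subsection{Main results}

Let $\|u(t)\|_{\mathcal H^s}$ be the $H^s$ norm of $(x,y,z)\mapsto u(t,x+ty,y,z)$. In the following statements $B_\beta>0$ is arbitrary, and $\DD$ is either $\R^2$ or $\R\times\T$.

\begin{theo}[Nonlinear stability]\label{thm1}
Let $N\ge4$ be an integer. There are $\epsilon_0,C>0$, depending only on $\beta$ and $N$, with the following property. If $0<\nu\le1$ and $u_{in}$ is divergence free with
\[
\varepsilon:=\|u_{in}\|_{H^N(\T\times\DD)}\le\epsilon_0\nu^{2/3},
\]
then \eqref{NSC} has a unique global solution, and
\begin{align}
\|u_0\|_{L^\infty_tH^N}+\nu^{1/2}\|\nabla u_0\|_{L^2_tH^N}&\le C\varepsilon,\label{m1}\\
\|e^{\nu^{1/3}t}\nabla_{x,z}u_{\ne}\|_{L^\infty_t\mathcal H^{N-1}}
+\nu^{1/2}\|e^{\nu^{1/3}t}\nabla\nabla_{x,z}u_{\ne}\|_{L^2_t\mathcal H^{N-1}}&\le C\varepsilon,\label{m2}\\
\|(1+t)e^{\nu^{1/3}t}u^2_{\ne}\|_{L^\infty_t\mathcal H^{N-2}}&\le C\varepsilon.\label{m3}
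\end{align}
\end{theo}

\begin{theo}[Nonlinear instability]\label{thm2}
Let $0<\alpha<2/3$ and $\gamma=(2-3\alpha)/300$. For every $s\ge0$ there is $\varepsilon_*>0$ with the following property. If $0<\varepsilon\le\varepsilon_*$, $\nu\ge0$ and $\nu^\alpha\le\varepsilon$, then there are $T>0$ and a solution $u\in\bigcap_mC([0,T];H^m(\T\times\DD))$ of \eqref{NSC} such that
\[
\|u_{in}\|_{H^s}\le\varepsilon,\qquad \|u^2_{\ne}(T)\|_{L^2}\ge\varepsilon^{1-\gamma}.
\]
\end{theo}

Call $\alpha>0$ \emph{admissible in $H^N$} if there are $c,C>0$ such that, for all $\nu\in(0,1]$, data with $\|u_{in}\|_{H^N}\le c\nu^\alpha$ give global solutions with $\sup_t\|u(t)\|_{L^2}\le C\nu^\alpha$.

\begin{coro}[Sharp threshold]\label{cor}
On both domains and for every integer $N\ge4$, the exponent $\alpha$ is admissible in $H^N$ if and only if $\alpha\ge2/3$.
\end{coro}

\begin{rema}
With $N=5$, Theorem \ref{thm1} contains the Sobolev bounds of both stability theorems in \cite{LSWWZ}. It lowers $5/6$ to $2/3$ on $\T\times\R\times\T$. On $\T\times\R^2$ it reaches the endpoint and removes the $L^1$ hypothesis. We do not discuss pointwise dispersive decay of $u_0$.
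\end{rema}

\begin{rema}
The growth in Theorem \ref{thm2} is nonlinear: by Lemma \ref{lin1}, the linearized flow satisfies $\|u(t)\|_{L^2}\lesssim\|u_{in}\|_{H^1}$ uniformly in $t$ and $\nu$. Instability here means amplification by a power of $1/\varepsilon$. We do not claim that the perturbation reaches size one.
\end{rema}

\subsection{Obstacles and strategies}

\paragraph{Non-zero modes.}
After its critical time $t_c$, a Fourier mode of $u^2$ may decay almost as slowly as $(t-t_c)^{-1}$. This causes the logarithmic loss in \cite{LSWWZ}. We take time norms before summing over frequencies, in the manner of \cite{CL}, and bound $u^2$ in $L^1(0,2t_c)$ with no logarithm (Lemma \ref{lin2}). The price is a factor $t$ on the forcing. It comes with a gain of one derivative, which the divergence form of the nonlinearity can use.

\paragraph{Zero modes.}
We correct the $H^N$ energy by a cubic term, following the normal form method \cite{S}. Balancing near-resonant cubic terms against quartic terms leads to the condition $\varepsilon^{3/2}\ll\nu$. This scheme, with the same balance, appears in \cite{HLSWX} for a different dispersion relation, whose wave frequencies stay away from zero. In our problem the frequencies vanish and the resonances degenerate. We control them by factoring the energy flux in the helical basis of \cite{W}, and by the identity \eqref{ident}. That identity excludes space-time resonances of three $z$-dependent waves.

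\paragraph{Instability.}
For $\nu=0$, the field $(0,0,A_0\cos(x-ty))$ solves \eqref{NSC}. It is not damped, and its second $y$-derivative grows like $A_0t^2$. A slightly oblique wave that unmixes at a time of order $T$ scatters on this field and produces a new wave. The new wave unmixes later, with amplitude larger by roughly $A_0T^2$. Viscosity allows $T\approx\nu^{-1/3}$, which explains the exponent $2/3$. A long chain of such echoes, as in \cite{B,DM,DZ}, overcomes any Sobolev regularity. The difficulty is that the last wave must be larger than the field that drives it. We justify the expansion that far by means of a weight that gains on every resonant interaction.

\paragraph{Notation.}
We write $\jp{r}=(1+|r|^2)^{1/2}$. Superscripts on vectors denote components. Constants in $\lesssim$, $\sim$ and $O(\cdot)$ are independent of $\nu$, of time and of the frequencies.

\paragraph{Organization.}
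Section \ref{s2} contains the linear theory and Section \ref{s3} sets up the bootstrap. Zero and non-zero modes are estimated in Sections \ref{s4} and \ref{s5}. Theorem \ref{thm1} is proved in Section \ref{s6}. Section \ref{s7} proves Theorem \ref{thm2}, using only Section \ref{s2}, and then Corollary \ref{cor}.

\section{Preliminaries}\label{s2}

\subsection{Good unknowns and change of frame}

Write
\[
u(t,x+ty,y,z)=\int U(t,K)e^{i(kx+\xi y+lz)}\,dK,\qquad K=(k,\xi,l),
\]
where $dK$ is counting measure in the discrete variables and Lebesgue measure in the others. Set
\[
\txi=\xi-kt,\qquad \tK=(k,\txi,l),\qquad p=|\tK|^2,\qquad \kappa=(k^2+l^2)^{1/2}.
\]
Then \eqref{NSC} becomes
\begin{equation}\label{lin}
\partial_tU+\mathsf MU+\nu pU+i\tK P=F,\qquad \tK\cdot U=0,
\end{equation}
with $F=\cN(U,U)$, where
\[
\cN(U,V)(K)=-i\int\big(U(K_1)\cdot\tK_2\big)V(K_2)\,dK_1,\qquad K_2=K-K_1.
\]
A subscript $j$ on a symbol means evaluation at $K_j$. Incompressibility gives
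\begin{equation}\label{U2}
|U^2|\le\kappa|U|/|\tK|,\qquad U(K_1)\cdot\tK_2=U(K_1)\cdot\tK.
\end{equation}

For $k\ne0$ we use, as in \cite{CDW,LSWWZ}, the unknowns
\[
Q=pU^2=\kappa^2U^2-\txi(kU^1+lU^3),\qquad \Omega=lU^1-kU^3.
\]
Differentiating these expressions eliminates the pressure and gives
\begin{equation}\label{QO}
\begin{aligned}
(\partial_t+\nu p)Q&=-\beta l\,\Omega+F_Q, & F_Q&=\kappa^2F^2-\txi(kF^1+lF^3),\\
(\partial_t+\nu p)\Omega&=(\beta-1)l\,Q/p+F_\Omega,\qquad & F_\Omega&=lF^1-kF^3.
\end{aligned}
\end{equation}
The velocity is recovered from
\begin{equation}\label{rec}
\kappa^2U^1=l\Omega-k\txi\frac Qp,\qquad
\kappa^2U^3=-k\Omega-l\txi\frac Qp,\qquad
\kappa^2|U|^2=\frac{|Q|^2}p+|\Omega|^2.
\end{equation}

Let $S(t,t')$ be the orthogonal projection onto $\tK(t')^\perp$, followed by the flow of \eqref{lin} with $\nu=0$ and $F=0$. Let $E(t,t')=\exp(-\nu\int_{t'}^tp)$. Duhamel's formula reads
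\begin{equation}\label{duh}
U(t)=E(t,0)S(t,0)U(0)+\int_0^tE(t,t')S(t,t')F(t')\,dt'.
\end{equation}

\subsection{The Fourier multiplier}

We use the following variant of the stretching multipliers of \cite{BGM,LSWWZ,HLSWX}:
\[
a(t,K)=1+\kappa+\min_{0\le t'\le t}|\xi-kt'|.
\]
Note that $a\sim\jp K$ if $t=0$ or $k=0$. For a pair $(K_1,K_2)$, put
\[
\uk=\min(|k_1|,|k_2|)\ \text{ if }k_1k_2<0,\qquad \uk=0\ \text{ otherwise}.
\]

\begin{lemm}
For $K=K_1+K_2$ and any $U\in\mathbb C^3$,
\begin{align}
a(K)&\le a_1+a_2+t\uk\le2a_1a_2+t\uk,\label{sub}\\
\uk\,|U\cdot\tK_2|&\le\big(a_1|U|+(1+t)\uk\,|U^2|\big)a_2.\label{react}
\end{align}
\end{lemm}

\begin{proof}
Let $t_j\in[0,t]$ realize the minimum in $a_j$. If $k_1k_2\ge0$, then $k_1t_1+k_2t_2\in k[0,t]$. Otherwise assume $|k_2|\le|k_1|$ and write $k_1t_1+k_2t_2=kt_1+k_2(t_2-t_1)$. This proves \eqref{sub}. For \eqref{react}, use $|U\cdot\tK_2|\le\kappa_2|U|+|\txi_2||U^2|$, together with $\uk\le a_1$ and $|\txi_2|\le a_2+|k_2|t\le(1+t)a_2$.
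\end{proof}

\subsection{Linear estimates}

\begin{lemm}\label{lin1}
For $0\le t'\le t$ and every $K$, we have $a(t)\,|S(t,t')|\lesssim a(t')$.
\end{lemm}

\begin{proof}
For $k=0$, both $a$ and $\frac\beta{\beta-1}|U^1|^2+|U^2|^2+|U^3|^2$ are constant along the inviscid flow. For $k\ne0$, \eqref{QO} and \eqref{rec} give
\begin{equation}\label{en}
\mathsf e:=\kappa^{-2}\Big(\frac{|Q|^2}p+\frac\beta{\beta-1}|\Omega|^2\Big)\sim|U|^2,\qquad
\partial_t\mathsf e=-\frac{\partial_tp}{p}\,\frac{|Q|^2}{\kappa^2p}.
\end{equation}
Thus $p\,\mathsf e$ is non-increasing while $p$ decreases, and $\mathsf e$ is non-increasing afterwards. Hence $\mathsf e\min_{[0,t]}p\sim a^2|U|^2$ is non-increasing.
\end{proof}

For $k\ne0$ let $t_c=\xi/k$. Put $I_K=[0,2t_c]$ if $t_c>0$, and $I_K=\emptyset$ otherwise. Then
\begin{equation}\label{off}
|\tK|\gtrsim|k|(1+t)\qquad\text{for }t\ge0,\ t\notin I_K.
\end{equation}

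\begin{lemm}\label{lin2}
Let $k\ne0$ and $t'\in I_K$, and let $U$ solve \eqref{lin} with $\nu=0$ and $F=0$. Then
\[
\int_{t'}^{2t_c}|U^2(t)|\,dt\lesssim\Big(a(t')+\frac{\kappa t'}{|\tK(t')|}\Big)|U(t')|.
\]
\end{lemm}

\begin{proof}
Put $\tau=|k|(t-t_c)/\kappa$, $q=Q/\kappa^2$ and $J=B_\beta l^2/k^2$. With dots for $\tau$-derivatives,
\[
p=\kappa^2\jp\tau^2,\qquad U^2=\frac q{\jp\tau^2},\qquad \ddot q=-\frac{Jq}{\jp\tau^2},\qquad |\dot q|\lesssim\sqrt J\,|U|.
\]
Let $\tau'$ and $\tau_2$ correspond to $t'$ and $2t_c$. Let $\tau_1=\max(1,\tau')$ and $m=a(t')|U(t')|/\kappa$. By Lemma \ref{lin1} and \eqref{U2}, for $\tau\ge\tau'$,
\[
|q|\lesssim m\quad(\tau\le1),\qquad |q|/\tau+|U|\lesssim m\quad(\tau\ge1).
\]
Since $dt\le\kappa\,d\tau$, the range $\tau\le1$ contributes $O(\kappa m)$, which is acceptable. It remains to estimate $Y=\int_{\tau_1}^{\tau_2}|q|\tau^{-2}d\tau$ when $\tau_2>\tau_1$.

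\emph{Case $J\ge1/8$.} Here $\mathsf e=X_1^2+X_2^2$, with $X_1=|q|/\jp\tau$ and $X_2=|\dot q|/\sqrt J$. The quantity $\tilde{\mathsf e}=\mathsf e-\Rea(\bar q\dot q)/(4J\jp\tau)$ is comparable to $\mathsf e$. For $\tau\ge1$, \eqref{en} gives
\[
\jp\tau\frac{d\tilde{\mathsf e}}{d\tau}\le-\Big(\sqrt2-\frac14\Big)X_1^2-\frac14X_2^2+\frac{X_1X_2}{\sqrt2}\le-\frac{\mathsf e}8.
\]
Hence $X_1\lesssim m(\tau_1/\tau)^c$ for some $c>0$, and $Y\lesssim m$.

\emph{Case $J<1/8$.} Now $\kappa\sim|k|$, so $dt\sim d\tau$. Let $\mu\in[0,\frac12)$ solve $\mu(1-\mu)=J$, so that $J\le\mu\le2J$. The function $r=\dot q-\mu q/\tau$ satisfies
\[
\dot r=-\frac\mu\tau r+\frac{Jq}{\tau^2\jp\tau^2},\qquad
\frac d{d\tau}\frac q\tau=-\frac{1-\mu}\tau\,\frac q\tau+\frac r\tau.
\]
Since $|\dot q(\tau_1)-\dot q(\tau')|\lesssim Jm$, we have $|r(\tau_1)|\lesssim|U(t')|+Jm$. The first equation then gives
\[
|r(\tau)|\lesssim\big(|U(t')|+Jm\big)(\tau_1/\tau)^\mu.
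\]
The second equation, together with $J\le\mu$, gives
\[
Y\lesssim m+\int_{\tau_1}^{\tau_2}\frac{|r|}\tau\,d\tau\lesssim m+|U(t')|\log\frac{\tau_2}{\tau_1}.
\]
Finally $\tau_2\le t'+|\tau'|$, so
\[
\log\frac{\tau_2}{\tau_1}\le\frac{\tau_2}{\jp{\tau'}}+\frac{\jp{\tau'}}{\tau_1}\lesssim\frac{t'}{\jp{\tau'}}+a(t')=\frac{\kappa t'}{|\tK(t')|}+a(t').\qedhere
\]
\end{proof}

\section{Construction of the energy functionals}\label{s3}

In Sections \ref{s3}--\ref{s6} we fix $N\ge4$ and $0<\nu\le1$, and set
\[
T=\nu^{-1/3},\qquad \|\varphi\|_\star=\|\jp K^{N-1}\varphi\|_{L^2(dK)}.
\]
Let $u\in C([0,t_*];H^N)\cap L^2(0,t_*;H^{N+1})$ solve \eqref{NSC}. All time norms are restricted to $[0,t_*]$. Put $f=a|U|$, and let $f_0$ and $f_{\ne}$ be its restrictions to $k=0$ and $k\ne0$. Define
\begin{align*}
\mathsf n(K)&=\one_{k\ne0}\Big(\|e^{t/T}f\|_{L^\infty_t}+\nu^{1/2}\|e^{t/T}|\tK|f\|_{L^2_t}+\|e^{t/(2T)}U^2\|_{L^1_t(I_K)}\Big),\\
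\cX&=\|u_0\|_{L^\infty_tH^N}+\nu^{1/2}\|\nabla u_0\|_{L^2_tH^N}+\|\mathsf n\|_\star.
\end{align*}
Observe that $\|f_0\|_\star\sim\|u_0\|_{H^N}$.

\begin{prop}\label{boot}
There is $c_0>0$ such that $T^2\cX\le c_0$ implies $\cX\lesssim\|u_{in}\|_{H^N}+T^2\cX^2$.
\end{prop}

Two lemmas will serve for both types of modes. The first concerns
\[
F=\cN(U,U)-\cN(U_0,U_0),
\]
which collects all interactions involving a non-zero mode.

\begin{lemm}\label{force}
There are $G_1,G_2,G_3\ge0$ such that $a|F|\lesssim G_1+G_2$, $\ \kappa t|F|/|\tK|\lesssim G_3$, and
\[
\Big\|\,T^{1/2}\|e^{t/T}G_1\|_{L^2_t}+\|e^{t/T}G_2\|_{L^1_t}+\|e^{t/(2T)}G_3\|_{L^1_t}\Big\|_\star\lesssim T^2\cX^2.
\]
\end{lemm}

\begin{proof}
By \eqref{U2} and \eqref{off}, $(1+t)\uk\,|U^2(K_1)|\lesssim f(K_1)$ for $t\notin I_{K_1}$. So, by \eqref{sub} and \eqref{react}, we may take
\begin{align*}
G_1&=f_{\ne}*(|\tK|f)+f_0*(|\tK|f_{\ne}),\\
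G_2&=t\,f_{\ne}*f_{\ne}+t(1+t)\int\uk\,\one_{t\in I_{K_1}}|U^2(K_1)|\,f_{\ne}(K_2)\,dK_1.
\end{align*}
By \eqref{U2} and $\kappa\le2a_1a_2$, we may take $G_3=t\,f_{\ne}*f$.

Since $N-1>5/2$, Young's inequality gives
\[
\Big\|\int\min\big(\jp{K_1},\jp{K_2}\big)|\varphi(K_1)||\varphi'(K_2)|\,dK_1\Big\|_\star\lesssim\|\varphi\|_\star\|\varphi'\|_\star.
\]
Applied at each time, this bounds the $G_1$ term by $CT^{1/2}\nu^{-1/2}\cX^2=CT^2\cX^2$. With Minkowski's inequality, it bounds the $G_3$ term and the first part of the $G_2$ term by $C\cX^2\int_0^\infty te^{-t/(2T)}dt\lesssim T^2\cX^2$.

In the second part of $G_2$, use $e^{t/T}f_{\ne}\le\mathsf n$ and $t(1+t)\lesssim T^2e^{t/(2T)}$, and integrate first in time. The result is at most $CT^2\int\uk\,\mathsf n(K_1)\mathsf n(K_2)\,dK_1$, and the same convolution inequality applies.
\end{proof}

\begin{lemm}\label{scalar}
Fix $K$ and let $\widetilde E(t,t')=E(t,t')^{1/2}e^{-2(t-t')/T}$. Suppose that
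\[
0\le\varphi(t)\le\widetilde E(t,0)\varphi_{in}+\int_0^t\widetilde E(t,t')(G_1+G_2)(t')\,dt'
\]
with $\varphi_{in}\ge0$. Then
\[
\|e^{t/T}\varphi\|_{L^\infty_t}+\nu^{1/2}\|e^{t/T}|\tK|\varphi\|_{L^2_t}
\lesssim\varphi_{in}+T^{1/2}\|e^{t/T}G_1\|_{L^2_t}+\|e^{t/T}G_2\|_{L^1_t}.
\]
\end{lemm}

\begin{proof}
We have $e^{t/T}\varphi\le Z$, where $Z'+(\frac12\nu p+T^{-1})Z=e^{t/T}(G_1+G_2)$ and $Z(0)=\varphi_{in}$. Multiply this equation by $Z$, integrate, and apply Young's inequality.
\end{proof}

\section{Energy estimates for zero modes}\label{s4}

\begin{prop}\label{zero}
If $T^2\cX\le c_0$ with $c_0$ small, then
\[
\|u_0\|_{L^\infty_tH^N}+\nu^{1/2}\|\nabla u_0\|_{L^2_tH^N}\lesssim\|u_{in}\|_{H^N}+T^2\cX^2.
\]
\end{prop}

The main step is an estimate for the $x$-independent system.

\begin{prop}\label{streak}
There is $c_1>0$ with the following property. Let $v(t,y,z)\in C_tH^N\cap L^2_tH^{N+1}$ solve
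\begin{equation}\label{veq}
\partial_tv+\mathsf Mv-\nu\Delta v+\nabla P=-v\cdot\nabla v+G,\qquad \operatorname{div}v=0,
\end{equation}
on $[0,t_*]\times\DD$, with $\|v\|_{L^\infty_tH^N}\le c_1\nu^{2/3}$. Then
\[
\|v\|_{L^\infty_tH^N}+\nu^{1/2}\|\nabla v\|_{L^2_tH^N}\lesssim\|v(0)\|_{H^N}+\|G\|_{L^1_tH^N}.
\]
\end{prop}

\subsection{The wave decomposition and the energy flux}

Let $c_\beta=\operatorname{sgn}(\beta)\sqrt{B_\beta}$ and $V=(\beta v^1/c_\beta,v^2,v^3)$, and rescale $G^1$ in the same way. Since nothing depends on $x$, equation \eqref{veq} becomes
\[
\partial_tV+c_\beta e_3\times V-\nu\Delta V+\nabla P=-V\cdot\nabla V+G.
\]
In this section $K=(\xi,l)$. For $\sigma=\pm|K|$, set
\[
\mathbf e(K,\sigma)=2^{-1/2}\big(1,\ il/\sigma,\ -i\xi/\sigma\big),\qquad \omega=l/\sigma.
\]
These two vectors form an orthonormal basis of $(0,\xi,l)^\perp$. They are eigenvectors of the curl, with eigenvalue $\sigma$. Writing $\widehat V=\sum_\pm\psi\,\mathbf e$, we find
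\begin{equation}\label{psi}
\partial_t\psi=(ic_\beta\omega-\nu\sigma^2)\psi+\psi_{NL}+\psi_G,
\end{equation}
where $\psi_{NL}$ and $\psi_G$ are the corresponding components of $-V\cdot\nabla V$ and $G$.

Let $\|\psi\|=\|\jp K^N\psi\|_{L^2}$ and $\|\psi\|_1=\||K|\psi\|$. For a symbol $m$, put
\[
\cT_m(\psi_1,\psi_2,\psi_3)=\sum_{\pm,\pm,\pm}\int_{K_1+K_2+K_3=0}m\prod_{j=1}^3\psi_j(K_j,\sigma_j).
\]
The nonlinearity conserves the $L^2$ norm, and it equals $-\operatorname{curl}V\times V$ up to a gradient. Hence $\mathcal E=\|V\|_{L^2}^2+\||\nabla|^NV\|_{L^2}^2$ satisfies
\begin{equation}\label{flux}
\mathcal E'+c\nu\|\psi\|_1^2\le\cT_M(\psi,\psi,\psi)+C\|\psi\|\|\psi_G\|.
\end{equation}
Here $\cT_M(\psi,\psi,\psi)$ is real, and $M$ is a constant multiple of the symmetrization of $\sigma_1\sigma_3^{2N}\det(\mathbf e_1,\mathbf e_2,\mathbf e_3)$, with $\mathbf e_j=\mathbf e(K_j,\sigma_j)$.

Symmetrization replaces $\sigma_1\sigma_3^{2N}$ by an alternating homogeneous polynomial of degree $2N+1$. That polynomial is divisible by $\prod_{i<j}(\sigma_i-\sigma_j)$. Also $\sum_j\sigma_j\mathbf e_j=2^{-1/2}(\sum_j\sigma_j,0,0)$, which evaluates the determinant. We obtain
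\begin{equation}\label{M1}
|M|\lesssim\big(\max_j|K_j|\big)^{2N-2}\,
\frac{|K_1\wedge K_2|\,|\sigma_1+\sigma_2+\sigma_3|}{|\sigma_1\sigma_2\sigma_3|}\prod_{i<j}|\sigma_i-\sigma_j|.
\end{equation}
Suppose $|K_3|\le|K_2|\le|K_1|$. Then either $|\sigma_1-\sigma_2|$ or $|\sigma_1+\sigma_2+\sigma_3|$ is at most $2|K_3|$. Therefore
\begin{equation}\label{M2}
|M|\lesssim\theta\,|K_3||K_1|^{2N},\qquad \theta:=\frac{|K_1\wedge K_2|}{|K_1||K_3|}\le1.
\end{equation}

\subsection{The trilinear estimates}

Define the symmetric symbols
\[
\Phi=\omega_1+\omega_2+\omega_3,\qquad \lambda=\nu^{2/3}\max_j\jp{K_j},\qquad m=\frac M{ic_\beta\Phi+\lambda}.
\]

\begin{lemm}\label{tri}
On both domains,
\begin{align*}
|\cT_m(\psi,\psi,\psi')|&\lesssim\min\big\{\nu^{-2/3}\|\psi\|,\ \nu^{-1/3}\|\psi\|_1\big\}\,\|\psi\|\,\|\psi'\|,\\
|\cT_{(\lambda+\nu\sum_j\sigma_j^2)m}(\psi,\psi,\psi)|&\lesssim\nu^{1/3}\|\psi\|\,\|\psi\|_1^2.
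\end{align*}
\end{lemm}

\begin{proof}
Fix the three signs and dyadic numbers $H\ge L$. Let $\mathcal A$ be the set where $|K_3|\le|K_2|\le|K_1|$, $|K_1|\sim H$ and $|K_3|\sim L$. On this set $|K_2|\sim H$ and $\lambda\sim\lambda_H:=\nu^{2/3}\jp H$. We claim that
\begin{equation}\label{block}
\int_{\mathcal A}|m|\prod_j|\psi_j|\lesssim\min\{\nu^{-2/3},\nu^{-1/3}\jp H\}\,H^{2N}L^{1/2}\jp L^{3/2}\prod_j\|\psi_j\|_{L^2}.
\end{equation}
The lemma follows from \eqref{block} by Cauchy--Schwarz in $L$ and in $H$. Indeed, $\sum_LL\jp L^{3-2N}<\infty$, $H^N\jp H\le H\jp H^N$, and at least one of the two high-frequency factors is $\psi$.

By Cauchy--Schwarz, for any $\mathcal A'\subset\mathcal A$ and either choice of $i\in\{1,2\}$,
\[
\int_{\mathcal A'}|m|\prod_j|\psi_j|\le\mathsf C_i(\mathcal A')\prod_j\|\psi_j\|_{L^2},\qquad
\mathsf C_i(\mathcal A'):=\sup_{K_i}\|m\one_{\mathcal A'}\|_{L^2(dK_3)}.
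\]
The set $\{|K_3|\lesssim L\}$ has measure $O(L\jp L)$. So \eqref{M2} and $\lambda\ge\nu^{2/3}$ give the first bound in \eqref{block}.

For the second bound, let $\{i,j\}=\{1,2\}$ and fix $K_i$. Then $\nabla_{K_3}\Phi=\nabla\omega_3-\nabla\omega_j$. Along any line in the $K_3$-plane, $\Phi$ is a semialgebraic function of bounded complexity. It therefore has a bounded number of intervals of monotonicity. If $\partial$ is the derivative along the line, it follows that
\begin{equation}\label{line}
\int\frac{|\partial\Phi|}{(|\Phi|+\lambda_H)^2}\lesssim\frac1{\lambda_H}.
\end{equation}

\emph{Case 1: $\DD=\R^2$.} Where $|\Phi|\ge1/2$, we have $|m|\lesssim LH^{2N}$, which suffices. Where $|\Phi|<1/2$, the three numbers $\omega_n$ cannot all lie within $1/6$ of $\{\pm1\}$. The vector $\nabla\omega$ is orthogonal to $K$ and has length $\sqrt{1-\omega^2}/|K|$. So $\max_n|\nabla\omega_n|\gtrsim1/H$.

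For $j=1,2$, the sine of the angle between $K_j$ and $K_3$ is at least $\theta$ in absolute value. Hence
\[
|\nabla\omega_3-\nabla\omega_j|\ge\theta\max\big(|\nabla\omega_3|,|\nabla\omega_j|\big).
\]
The region thus splits into two parts, $j=1,2$, on which $\theta\lesssim H|\nabla\omega_3-\nabla\omega_j|$. On each part, \eqref{M2} and \eqref{line}, used in both coordinate directions, give
\[
\mathsf C_i^2\lesssim L^2H^{4N}\cdot H\int_{|K_3|\lesssim L}\frac{|\nabla_{K_3}\Phi|\,dK_3}{(|\Phi|+\lambda_H)^2}\lesssim\nu^{-2/3}L^3H^{4N}.
\]

\emph{Case 2: $\DD=\R\times\T$ and $l_1l_2l_3=0$.} If all $l_n$ vanish, then $M=0$. Otherwise exactly one vanishes, say $l_n$. Let $j,j'$ be the other two indices. Then
\[
|K_1\wedge K_2|=|\sigma_nl_j|,\qquad |\Phi|=\frac{|l_j||\sigma_j-\sigma_{j'}|}{|\sigma_j\sigma_{j'}|}.
\]
So \eqref{M1} gives $|M|\lesssim H^{2N+1}|\Phi|$. Hence $|m|\lesssim H^{2N+1}$, which suffices.

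\emph{Case 3: $\DD=\R\times\T$ and $l_1l_2l_3\ne0$.} Now $L\gtrsim1$ and $|\omega_1\omega_2\omega_3|\gtrsim H^{-2}L^{-1}$. Write $\omega'=\partial_\xi\omega$. Since $\xi\omega'=\omega^3-\omega$ and $\xi_1+\xi_2+\xi_3=0$,
\begin{equation}\label{ident}
\xi_1(\omega_1'-\omega_3')+\xi_2(\omega_2'-\omega_3')=\sum_n\omega_n^3-\Phi=3\omega_1\omega_2\omega_3+O(|\Phi|).
\end{equation}
So at each point either $|\Phi|\gtrsim H^{-2}L^{-1}$, or $|\omega_j'-\omega_3'|\gtrsim H^{-3}L^{-1}$ for some $j\in\{1,2\}$.

In the first region $(|\Phi|+\lambda_H)^{-2}\lesssim H^2L/\lambda_H$, and $K_3$ ranges over a set of measure $O(L^2)$. In the other two regions, apply \eqref{line} in $\xi_3$ and sum over the $O(L)$ values of $l_3$. In each region, for a suitable $i$,
\[
\mathsf C_i^2\lesssim L^2H^{4N}\cdot\frac{H^3L^2}{\lambda_H}\lesssim\nu^{-2/3}H^{4N+2}L^4.
\]
This proves \eqref{block}.
\end{proof}

\subsection{Proof of Propositions \ref{streak} and \ref{zero}}

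\begin{proof}[Proof of Proposition \ref{streak}]
Let $\widetilde{\mathcal E}=\mathcal E-\Rea\cT_m(\psi,\psi,\psi)$. By Lemma \ref{tri}, $\widetilde{\mathcal E}\sim\|\psi\|^2$ if $c_1$ is small. Since $ic_\beta\Phi m=M-\lambda m$, equation \eqref{psi} gives
\[
\frac d{dt}\cT_m(\psi,\psi,\psi)=\cT_M(\psi,\psi,\psi)-\cT_{(\lambda+\nu\sum\sigma_j^2)m}(\psi,\psi,\psi)+3\cT_m(\psi,\psi,\psi_{NL}+\psi_G).
\]
The first term cancels the flux in \eqref{flux}. Moreover $\|\psi_{NL}\|\lesssim\|\psi\|\|\psi\|_1$, because $H^N$ is an algebra. So Lemma \ref{tri} yields
\[
\widetilde{\mathcal E}'+c\nu\|\psi\|_1^2\le C\big(\nu^{1/3}\|\psi\|+\nu^{-1/3}\|\psi\|^2\big)\|\psi\|_1^2+C\big(1+\nu^{-2/3}\|\psi\|\big)\|\psi\|\|\psi_G\|.
\]
The first coefficient on the right is $O(c_1\nu)$, so that term is absorbed on the left. Integration in time finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{zero}]
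Lemma \ref{force} controls the forcing only frequency by frequency, so we first remove it with a damped corrector. For $k=0$ let
\[
\widehat w(t)=\int_0^te^{-2(t-t')/T}E(t,t')S(t,t')F(t')\,dt'.
\]
By Lemmas \ref{lin1}, \ref{force} and \ref{scalar},
\[
\mathcal W:=\|e^{t/T}w\|_{L^\infty_tH^N}+\nu^{1/2}\|e^{t/T}\nabla w\|_{L^2_tH^N}\lesssim T^2\cX^2\lesssim\cX.
\]
The difference $v=u_0-w$ solves \eqref{veq}, with $v(0)=u_0(0)$ and
\[
G=\frac2Tw-w\cdot\nabla u_0-v\cdot\nabla w.
\]
The exponential decay of $w$ gives
\[
\|G\|_{L^1_tH^N}\lesssim\mathcal W\big(1+T^{1/2}\nu^{-1/2}\cX\big)\lesssim T^2\cX^2.
\]
Also $\|v\|_{L^\infty_tH^N}\lesssim\cX\le c_0\nu^{2/3}$. So Proposition \ref{streak} applies when $c_0$ is small, and the claim follows.
\end{proof}

\section{Energy estimates for non-zero modes}\label{s5}

\begin{prop}\label{nonzero}
We have $\|\mathsf n\|_\star\lesssim\|u_{in}\|_{H^N}+T^2\cX^2$.
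\end{prop}

\begin{proof}
For $k\ne0$, the forcing in \eqref{duh} is the $F$ of Lemma \ref{force}. Since $\int_{t'}^tp\ge(t-t')^3/12$, we have $E\lesssim\widetilde E$. Lemmas \ref{lin1} and \ref{scalar} therefore bound the first two terms of $\mathsf n(K)$ by a constant times
\[
\mathsf b(K):=f(0,K)+T^{1/2}\|e^{t/T}G_1\|_{L^2_t}+\|e^{t/T}G_2\|_{L^1_t}.
\]
For the third term, use $e^{(t-t')/(2T)}E(t,t')\lesssim1$ and apply Lemma \ref{lin2} to each term of \eqref{duh}. The extra factor in that lemma vanishes at $t'=0$. Hence
\begin{align*}
\|e^{t/(2T)}U^2\|_{L^1_t(I_K)}&\lesssim f(0,K)+\int_0^{t_*}e^{t/(2T)}\Big(a+\frac{\kappa t}{|\tK|}\Big)|F|\,dt\\
&\lesssim\mathsf b(K)+\|e^{t/(2T)}G_3\|_{L^1_t}.
\end{align*}
Now take the norm $\|\cdot\|_\star$, and use Lemma \ref{force} and $\|f(0)\|_\star\sim\|u_{in}\|_{H^N}$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{s6}

Propositions \ref{zero} and \ref{nonzero} together prove Proposition \ref{boot}.

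The standard local theory gives a unique solution in $C_tH^N\cap L^2_tH^{N+1}$, which continues as long as its $H^N$ norm is bounded. On compact intervals of existence, $\jp K^{N+1}U$ and $\jp K^{N-1}\partial_tU$ lie in $L^2(dt\,dK)$. Hence $\jp K^N\sup_t|U|\in L^2(dK)$. It follows that $\cX$ is finite, and by dominated convergence it is continuous in $t_*$. At $t_*=0$ we have $\cX\lesssim\varepsilon$.

Since $T^2\varepsilon\le\epsilon_0$, Proposition \ref{boot} and a continuity argument give $\cX\lesssim\varepsilon$ throughout the interval of existence. As $\jp K\lesssim(1+t)a$, the $H^N$ norm cannot blow up in finite time, and the solution is global.

The bound on $\cX$ contains \eqref{m1}. It contains \eqref{m2} because $a\ge\kappa$. For $k\ne0$ we have $1+t\lesssim\jp K|\tK|$ and $|U^2|\le f/|\tK|$, which gives \eqref{m3}. \qed

\section{Proof of Theorem \ref{thm2} and Corollary \ref{cor}}\label{s7}

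\subsection{Choice of parameters}

Fix $\delta=(2-3\alpha)/4\in(0,\frac12)$ and an integer $n\ge3+12s/\delta$. From now on $T$ is a free large parameter, and constants may depend on $\beta,\delta,n,s$. Put
\[
h=\frac1{\lceil(\log T)^2\rceil},\qquad \rho=T^{\delta/12}.
\]
We often use that $h\log T\to0$, and that any power of $1/h$ is negligible compared with $\rho$.

Suppose $u$ solves \eqref{NSC} with viscosity $\nu$, is $2\pi$-periodic in $x$ and, in the periodic case, is $2\pi/h$-periodic in $z$. Then
\begin{equation}\label{scale}
h\,u(t,x/h,y/h,z/h)
\end{equation}
solves \eqref{NSC} on $\T\times\DD$ with viscosity $h^2\nu$. Its Sobolev norms differ from those of $u$ by at most fixed powers of $h$. So we work with
\[
l\in\R\ \text{ or }\ l\in h\Z,\qquad 0\le\nu\le T^{-3},\qquad t\in[0,T].
\]
The results of Section \ref{s2} hold for all real $l$ and remain available.

Let $\chi\in C_c^\infty(-1,1)$ be non-negative with integral one. According to the domain, set
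\[
\phi(\xi,l)=T^{2\delta}\chi(T^{2\delta}\xi)\,h^{-2}\chi(h^{-2}l)\qquad\text{or}\qquad
\phi(\xi,l)=T^{2\delta}\chi(T^{2\delta}\xi)\,\one_{l=0}.
\]
Define probability densities by $\phi_n(\xi,l)=\phi(\xi-2T,l-h)$ and $\phi_{k-1}=\phi_k*\phi$. The times and amplitudes of the echoes are
\[
t_k=\frac{2T}k,\qquad A_k=h^{2n}\rho^2T^{-2}(h^2\rho)^{2-k}\quad(1\le k\le n).
\]
The driving field has amplitude $A_0=h\rho T^{-2}$. Thus
\begin{equation}\label{gain}
A_{k-1}=hA_0T^2A_k\qquad(2\le k\le n).
\end{equation}
On $\{k\}\times\operatorname{supp}\phi_k$ we have
\[
\xi=2T+O(T^{-2\delta}),\quad l=h+O(h^2),\quad \txi=k(t_k-t)+O(1),\quad p\sim\jp{t-t_k}^2.
\]
On $\{-1\}\times\operatorname{supp}\phi$ we have $p\sim\jp t^2$. On all these sets $E(t,t')\sim1$, because $\nu T^3\le1$.

\subsection{The echo chain}

Let $\cB(U,V)$ be the solution of \eqref{lin} with zero data and $F=\cN(U,V)$. Define two solutions of \eqref{lin} with $F=0$ by their data:
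\[
b:\ (Q,\Omega)|_{t=0}=\one_{k=-1}(0,A_0\phi),\qquad C_n:\ (Q,\Omega)|_{t=0}=\one_{k=n}(A_n\phi_n,0).
\]
For $k=n,\dots,2$, set
\[
F_k=\cN(b,C_k)+\cN(C_k,b),\qquad C_{k-1}=\cB(b,C_k)+\cB(C_k,b).
\]
Then $C_k$ is supported in $\{k\}\times\operatorname{supp}\phi_k$. Let $(Q_k,\Omega_k)$ be its good unknowns.

The good unknowns of $b$ are real, and $|\Omega|\lesssim A_0\phi$ by Lemma \ref{lin1}. Since $|l|\le h^2$, \eqref{QO} gives $|Q|\lesssim h^2tA_0\phi$, and then $\Omega=(E(t,0)+O(h^4\log T))A_0\phi$. By \eqref{rec}, $b^3$ is real and non-negative, and
\begin{equation}\label{bb}
b^3\sim A_0\phi,\qquad |b^1|+\jp t|b^2|\lesssim h^2A_0\phi.
\end{equation}

\begin{lemm}\label{chain}
For $2\le k\le n$ there are complex numbers $\zeta_k$ of modulus one such that, for large $T$, for $t\in[0,T]$ and pointwise in $(\xi,l)$,
\begin{gather}
|Q_k|\lesssim\big(1+h^2(t-t_k)_+\big)A_k\phi_k,\qquad |\Omega_k|\lesssim hA_k\phi_k,\label{c1}\\
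\Rea(\bar\zeta_kQ_k)\gtrsim A_k\phi_k\qquad\text{if }|t-t_k|\le1/h,\label{c2}\\
\|F_k\|_{L^1_t}\lesssim D_k:=A_0TA_k\phi_{k-1}.\label{c3}
\end{gather}
\end{lemm}

\begin{proof}
\textbf{Step 1: reduction to an explicit term.} Let $F$ be the forcing in the equation of $C_k$. Eliminating $\Omega_k$ from \eqref{QO} gives
\begin{align*}
Q_k(t)&=Q_k^\flat(t)-B_\beta l^2\int_0^tE(t,t')(t-t')\frac{Q_k(t')}{p(t')}\,dt',\\
Q_k^\flat(t)&:=E(t,0)Q_k(0)+\int_0^tE(t,t')\big(F_Q(t')-\beta l(t-t')F_\Omega(t')\big)dt'.
\end{align*}
We claim that \eqref{c1} and \eqref{c2} follow if
\begin{equation}\label{suff}
|Q_k^\flat|\lesssim A_k\phi_k,\qquad \|F_\Omega\|_{L^1_t}\lesssim hA_k\phi_k,\qquad Q_k^\flat\text{ satisfies \eqref{c2}}.
\end{equation}
Let $\varpi(t)=1+h(t-t_k)_+$. Then $\int_0^T\varpi/p\,dt\lesssim1$. Since $t-t'\le(t-t_k)_++(t_k-t')_+$,
\[
l^2\int_0^t(t-t')\frac{\varpi(t')}{p(t')}\,dt'\lesssim h^2\big((t-t_k)_++\log T\big)\lesssim h\,\varpi(t).
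\]
So the integral term can be absorbed, and $|Q_k|\lesssim\varpi A_k\phi_k$. Inserting this bound again gives
\[
|Q_k-Q_k^\flat|\lesssim h^2\big((t-t_k)_++\log T\big)A_k\phi_k,\qquad \int_0^T\frac{|Q_k|}p\,dt\lesssim A_k\phi_k.
\]
Together with the equation for $\Omega_k$, these bounds prove the claim. For $k=n$, \eqref{suff} holds with $\zeta_n=1$.

\textbf{Step 2: the forcing.} Assume \eqref{c1} and \eqref{c2} for some $k\ge2$. Put $r=\jp{t-t_k}$ and $J_k=\{|t-t_k|\le1/h\}$. By \eqref{rec},
\[
|C_k^2|\lesssim(r^{-2}+h^2r^{-1})A_k\phi_k,\qquad |C_k|\lesssim(r^{-1}+h)A_k\phi_k.
\]
Hence
\[
\int_0^Tt|C_k^2|\,dt\lesssim TA_k\phi_k,\qquad
\int_{[0,T]\setminus J_k}t|C_k^2|\,dt+\int_0^T|C_k|\,dt\lesssim hTA_k\phi_k.
\]
In $\cN(C_k,b)$ we have $C_k\cdot\tK_2=tC_k^2+O(|C_k|)$. In $\cN(b,C_k)$, \eqref{bb} gives $|b\cdot\tK_2|\lesssim(h+h^2T/\jp t)A_0\phi$. Since $t_k\sim T$,
\[
\int_0^T\Big(h+\frac{h^2T}{\jp t}\Big)(r^{-1}+h)\,dt\lesssim h^2T.
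\]
Combining these bounds with \eqref{bb}, and setting $F^\sharp=-it\one_{J_k}\,C_k^2*b^3$, we get
\begin{equation}\label{FF}
\|F_k^1\|_{L^1_t}+\|F_k^2\|_{L^1_t}\lesssim h^2D_k,\qquad
\|F_k^3-F^\sharp\|_{L^1_t}\lesssim hD_k,\qquad \|F^\sharp\|_{L^1_t}\lesssim D_k.
\end{equation}
This proves \eqref{c3}. By \eqref{c2} and the positivity of $b^3$, we also have
\begin{equation}\label{pos}
\Rea(i\bar\zeta_kF^\sharp)\gtrsim r^{-2}D_k\qquad\text{on }J_k\cap[0,T].
\end{equation}

\textbf{Step 3: the next echo.} Let $k\ge3$. We check \eqref{suff} for $C_{k-1}$, whose forcing is $F_k$. By \eqref{gain}, $hTD_k=A_{k-1}\phi_{k-1}$. So $\|F_\Omega\|_{L^1_t}\lesssim D_k\le hA_{k-1}\phi_{k-1}$. By \eqref{QO} and \eqref{FF},
\[
Q_{k-1}^\flat(t)=l\int_0^tE(t,t')\big(\beta(k-1)(t-t')-\txi(t')\big)F^\sharp(t')\,dt'+O(h^2TD_k).
\]
In particular $|Q_{k-1}^\flat|\lesssim hTD_k$. If $t\in J_{k-1}$ and $t'\in J_k$, then $t'<t$ and
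\[
\beta(k-1)(t-t')-\txi(t')=(\beta-1)(k-1)(t_{k-1}-t_k)+O(1/h)=(\beta-1)t_k+O(1/h).
\]
This real factor has size $\sim T$ and a fixed sign, because $\beta\ne1$. Put $\zeta_{k-1}=-i\operatorname{sgn}(\beta-1)\zeta_k$. Then \eqref{pos} gives
\[
\Rea(\bar\zeta_{k-1}Q_{k-1}^\flat)\ge(c-Ch)\,hTD_k\qquad\text{on }J_{k-1}\cap[0,T].
\]
Thus \eqref{suff} holds, and the induction is complete.
\end{proof}

Write $U^*(K)=\overline{U(-K)}$. Our approximate solution is
\[
U^{app}=b+b^*+\sum_{k=1}^n(C_k+C_k^*).
\]
It corresponds to a real vector field. Let $\Sigma$ be its frequency support.

\subsection{Weighted bilinear estimates}

Define
\begin{gather*}
\Lambda=1+\kappa+\frac{|\xi|}T,\qquad \eta=\operatorname{dist}(\xi,2T\Z),\qquad
g(t)=\frac1{\log T}\Big(\frac1{\jp t}+\sum_{k=1}^n\frac1{\jp{t-t_k}}\Big),\\
\Gamma=g\Lambda+T^{2\delta-1}\eta,\qquad W=\exp\Big(\Lambda+\int_t^T\Gamma\,dt'\Big),\qquad \sa=a+T^{1/2}\one_{k=0}.
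\end{gather*}
We have $\int_0^Tg\lesssim1$ and $g\gtrsim(T\log T)^{-1}$. Since $\Lambda$ and $\eta$ are subadditive, $W(K_1+K_2)\le W_1W_2$. Moreover $W\sim1$ on $\Sigma$. The first term of $\Gamma$ compensates for the derivative in the nonlinearity. The second damps frequencies far from the harmonics of the chain.

Let
\[
\mathcal L=\{|k|=1,\ |\xi|\le T^{1-\delta}\},\qquad
\mathsf w(K)=\begin{cases}\rho^3,&K\in\mathcal L,\\ \rho^{|k|},&K\notin\mathcal L.\end{cases}
\]
Let $X$ be the Banach space of fields $U$, continuous in $t$ and with $\tK\cdot U=0$, with the norm
\[
\|U\|_X=\int\mathsf w\,[U]\,dK,\qquad [U](K)=\|W\sa U\|_{L^\infty_t}+\|\Gamma W\sa U\|_{L^1_t}.
\]
By \eqref{duh}, Lemma \ref{lin1} and $\partial_tW=-\Gamma W$, solutions of \eqref{lin} satisfy
\begin{equation}\label{linX}
[U]\lesssim|W\sa U|_{t=0}+\|W\sa F\|_{L^1_t}.
\end{equation}
Hence $[b]\lesssim A_0\phi$. By \eqref{c3} and \eqref{gain}, also $[C_k]\lesssim h^{-1}A_k\phi_k$ for $1\le k\le n$. Since $h^{-1}\rho^kA_k=h^{2n+3-2k}\rho^4T^{-2}$, we conclude that
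\begin{equation}\label{size}
\|b\|_X+\sum_{k=1}^n\|C_k\|_X\lesssim h\rho^4T^{-2}.
\end{equation}

Call a pair $(K_1,K_2)$ \emph{resonant} if the following three conditions hold: $k_1k_2<0$; $|\xi_1+\xi_2|>T^{1-\delta}$; and each $K_j$ with $|k_j|=1$ belongs to $\mathcal L$.

\begin{lemm}\label{bil}
For $U,V\in X$ we have the pointwise bound
\[
\mathsf w\,[\cB(U,V)]\lesssim\Theta\,T^2\log T\ (\mathsf w[U])*(\mathsf w[V]),
\]
where one may take
\begin{enumerate}
\item[(i)] $\Theta=\rho^2$ in general;
\item[(ii)] $\Theta=\rho^{-4}$ if $U$ or $V$ is supported in $\Sigma$;
\item[(iii)] $\Theta=\rho^{-10}$ if, in addition, $\operatorname{supp}U\times\operatorname{supp}V$ contains no resonant pair.
\end{enumerate}
\end{lemm}

\begin{proof}
Fix $K=K_1+K_2$. Let $f_1=W_1\sa_1|U(K_1)|$ and $f_2=W_2\sa_2|V(K_2)|$. By homogeneity we may assume $[U](K_1)=[V](K_2)=1$. Then
\[
f_j\le1,\qquad \int_0^T\Gamma_jf_j\,dt\le1,\qquad \int_0^T\Lambda_jf_j\,dt\lesssim T\log T.
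\]
In view of \eqref{linX}, we must estimate
\[
\mathcal I=\int_0^TW(K)\,\sa(K)\,|U(K_1)\cdot\tK_2|\,|V(K_2)|\,dt.
\]

Suppose that, for some number $e\ge0$,
\begin{equation}\label{ee}
\sa(K)\lesssim a_1\sa_2+e\,\uk\qquad\text{on }[0,T].
\end{equation}
By \eqref{sub}, this always holds with $e=T$; note that $k=0$ forces $\uk\ge1$ or $k_2=0$. Using $|\tK_2|\lesssim T\Lambda_2$, \eqref{U2} and \eqref{react}, we get $\mathcal I\lesssim\mathcal I_1+\mathcal I_2$, where
\[
\mathcal I_1=\int_0^T\Lambda_2(1+T\vartheta)f_1f_2\,dt,\qquad
\mathcal I_2=e\int_0^T\Big(1+\frac{T|k_1|}{|\tK_1|}\Big)f_1f_2\,dt,\qquad
\vartheta=\frac{a_1\kappa_1}{\sa_1|\tK_1|}\le1.
\]

\emph{The term $\mathcal I_1$.} In general $\mathcal I_1\lesssim T^2\log T$. If $K_1\in\Sigma$, then $1+T\vartheta\lesssim gT\log T$, so $\mathcal I_1\lesssim T\log T$. If $K_2\in\Sigma$, then $\Lambda_2\lesssim1$, and we use
\[
\vartheta\lesssim T^{-1/2}\Lambda_1+\one_{k_1\ne0}\,T^{1/2}\frac{\kappa_1}{p_1},\qquad
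\int_\R\frac{\kappa_1}{p_1}\,dt\le\pi\quad(k_1\ne0).
\]
For $k_1=0$, the bound on $\vartheta$ follows from $\sa_1\ge T^{1/2}$ and $a_1\le1+2|K_1|$. For $k_1\ne0$ it is the inequality of arithmetic and geometric means. Thus $\mathcal I_1\lesssim T^{3/2}\log T\le T^{2-\delta}\log T$ whenever $K_1$ or $K_2$ lies in $\Sigma$.

\emph{The term $\mathcal I_2$.} Since $\int_0^T|k_1||\tK_1|^{-1}dt\lesssim\log T$, we always have $\mathcal I_2\lesssim eT\log T$. For a non-resonant pair we claim that $e$ can be chosen so that $\mathcal I_2\lesssim T^{2-\delta}\log T$. There are four cases.
\begin{itemize}
\item If $k_1k_2\ge0$, then \eqref{ee} holds with $e=0$.
\item If $k_1k_2<0$ and $|\xi|\le T^{1-\delta}$, then $\sa(K)\lesssim\kappa_1+\kappa_2+T^{1-\delta}$. So we may take $e=T^{1-\delta}$.
\item If $|k_j|=1$ and $|\xi_j|\ge3T/2$ for some $j$, then $T\uk\le T\le2a_j$. So we may take $e=0$.
\item If $|k_j|=1$ and $T^{1-\delta}<|\xi_j|<3T/2$ for some $j$, then $\eta_j\ge T^{1-\delta}$ and $\Gamma_j\ge T^\delta$. Taking $e=T$ gives $\mathcal I_2\lesssim T^2\|f_j\|_{L^1_t}\le T^{2-\delta}$.
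\end{itemize}

\emph{The weight $\mathsf w$.} We always have $\mathsf w(K)\le\rho^2\mathsf w_1\mathsf w_2$. This proves (i). It also proves (iii), since $\rho^2T^{-\delta}=\rho^{-10}$.

For a resonant pair, $K\notin\mathcal L$, so $\mathsf w(K)=\rho^{|k_1|+|k_2|-2\uk}$. Either $\uk\ge2$, or $\uk=1$ and one of the $K_j$ lies in $\mathcal L$. In both cases $\mathsf w(K)\le\rho^{-4}\mathsf w_1\mathsf w_2$. Together with the bound for non-resonant pairs, this proves (ii).
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $U^{lin}=b+b^*+C_n+C_n^*$. We solve $U=U^{lin}+\cB(U,U)$ in the form $U=U^{app}+R$. The equation for $R$ is
\begin{equation}\label{Req}
R=\mathcal R+\cB(U^{app},R)+\cB(R,U^{app})+\cB(R,R),
\end{equation}
where $\mathcal R=U^{lin}+\cB(U^{app},U^{app})-U^{app}$.

The residual $\mathcal R$ is the sum of all interactions between pieces of $U^{app}$, except $\{b,C_k\}$ and $\{b^*,C_k^*\}$ with $k\ge2$. Those with $k_1k_2<0$ are of two kinds. For $\{b,b^*\}$ and $\{C_k,C_j^*\}$, we have $|\xi_1+\xi_2|\lesssim1$. For $\{b,C_1\}$ and $\{b^*,C_1^*\}$, one factor has $|k|=1$ and lies outside $\mathcal L$. So no pair is resonant, and Lemma \ref{bil}(iii) with \eqref{size} gives
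\[
\|\mathcal R\|_X\lesssim(h\log T)\,r_0,\qquad r_0:=h\rho^{-2}T^{-2}.
\]
By Lemma \ref{bil}(ii) and \eqref{size}, the linear terms in \eqref{Req} have norm $O(h\log T)$ on $X$. By Lemma \ref{bil}(i), the quadratic term has Lipschitz constant $O(h\log T)$ on the ball of radius $r_0$. For large $T$, the Picard iterates $R_j$ starting from $0$ therefore converge to a solution with
\[
R=R^*,\qquad \|R\|_X\le r_0.
\]

Since Lemma \ref{bil} is a pointwise convolution bound, Young's inequality also gives
\[
\|\mathsf w[R_{j+1}]\|_{L^2}\le\|\mathsf w[\mathcal R]\|_{L^2}+\tfrac12\|\mathsf w[R_j]\|_{L^2},
\]
and the first term on the right is finite. By Fatou's lemma, $[R]\in L^2(dK)$. As $W\ge e^\Lambda$, the field $U$ defines a real solution of \eqref{NSC} that lies in $C([0,T];H^m)$ for every $m$.

At time $T=t_2$ we have $p\sim1$ on $\Sigma_2=\{2\}\times\operatorname{supp}\phi_2$, and $U^{app}=C_2$ there. By \eqref{c2}, and because $r_0=o(A_2)$,
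\[
\int_{\Sigma_2}|U^2(T,K)|\,dK\ge cA_2-r_0\gtrsim A_2=h^{2n}\rho^2T^{-2}.
\]
The set $\Sigma_2$ has measure $O(T^{-2\delta})$. So $\|U^2(T)\|_{L^2(\Sigma_2)}\gtrsim T^\delta A_2$.

At time $0$ we have $U=U^{lin}$. Moreover $\|\phi\|_{L^2}\lesssim h^{-1}T^\delta$, and $T^sA_n\le A_0$ by the choice of $n$. Let $u$ now denote the rescaled solution \eqref{scale}. For some fixed $C$,
\[
\|u_{in}\|_{H^s}\le h^{-C}\rho\,T^{\delta-2},\qquad \|u^2_{\ne}(T)\|_{L^2}\ge h^C\rho^2T^{\delta-2}.
\]
Such a solution exists for every viscosity in $[0,h^2T^{-3}]$.

Given a small $\varepsilon$, define $T$ by
\[
\varepsilon=\rho^{3/2}T^{\delta-2}=T^{-(2-9\delta/8)}.
\]
Since $2-9\delta/8>2-4\delta=3\alpha$, the hypothesis $\nu^\alpha\le\varepsilon$ implies $\nu\le h^2T^{-3}$. Also $T\ge\varepsilon^{-1/2}$. We conclude that $\|u_{in}\|_{H^s}\le\varepsilon$ and
\[
\|u^2_{\ne}(T)\|_{L^2}\ge\varepsilon\rho^{1/3}\ge\varepsilon^{1-\delta/72}\ge\varepsilon^{1-\gamma}.\qedhere
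\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Every $\alpha\ge2/3$ is admissible by Theorem \ref{thm1}. Let $0<\alpha<\alpha'<2/3$ and $c>0$. For small $\nu$, the number $\varepsilon=c\nu^\alpha$ satisfies $\nu^{\alpha'}\le\varepsilon$. Theorem \ref{thm2}, with exponent $\alpha'$ and $s=N$, gives data with $\|u_{in}\|_{H^N}\le c\nu^\alpha$ for which $\nu^{-\alpha}\|u(T)\|_{L^2}\to\infty$ as $\nu\to0$. So $\alpha$ is not admissible.
\end{proof}

\end{document}
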